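\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Immersed ancient solutions to mean curvature flow]{Convexity and uniqueness of immersed ancient solutions to mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that a complete, immersed, uniformly two-convex ancient solution to mean curvature flow in $\mathbb{R}^{n+1}$ ($n \geq 3$) is a shrinking sphere, a shrinking cylinder, the bowl soliton, or the ancient oval. We do not assume convexity, noncollapsing, or any bound on area or curvature. We also show that every properly immersed ancient solution with $H>0$ and $|A| \leq \Lambda H$ is weakly convex. Both results follow from a local convexity estimate whose constants depend only on the dimension and the pinching. It is proved by a maximum principle on a space of loops.
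\end{abstract}
\maketitle

\section{Introduction}

Let $F: M \times (-\infty,0] \to \mathbb{R}^{n+1}$ be a smooth ancient solution of mean curvature flow, where $M$ is a connected $n$-manifold without boundary and each $F(\cdot,t)$ is an immersion. We always assume $H>0$, and we write $\lambda_1 \leq \hdots \leq \lambda_n$ for the principal curvatures. The flow is \textit{uniformly $k$-convex} if $\lambda_1+\hdots+\lambda_k \geq \beta H$ for a constant $\beta>0$.

Brendle and Choi \cite{Brendle-Choi} proved that, for $n \geq 3$, the rotationally symmetric translator (the bowl soliton) is the only noncompact ancient solution which is strictly convex, uniformly two-convex, and noncollapsed. We show that uniform two-convexity by itself is enough for a classification:

\begin{theorem}
\label{main.thm}
Let $n \geq 3$. Every complete, immersed, uniformly two-convex ancient solution in $\mathbb{R}^{n+1}$ is a family of shrinking round spheres, a family of shrinking round cylinders $S^{n-1} \times \mathbb{R}$, a bowl soliton, or an $O(n) \times O(1)$-symmetric ancient oval.
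\end{theorem}

Completeness is understood locally uniformly in time. That is, a flow is \textit{complete} if, for each compact set $K \subset M$, each compact time interval $I$, and each $r>0$, the union over $t \in I$ of the $r$-neighborhoods of $K$ in $(M,g(t))$ is relatively compact. A flow is \textit{proper} if $F$ is proper on $M \times I$ for each compact interval $I$. Proper flows are complete. So are flows which have complete time slices and bounded curvature on compact time intervals.

For flows which bound convex domains, Theorem \ref{main.thm} is due to Bourni, Langford, and Lynch \cite{BLL}, who removed the noncollapsing assumption from \cite{Brendle-Choi} and from its compact counterpart \cite{ADS}. We use their result. Our contribution is the proof of convexity, which applies to a much larger class of flows:

\begin{theorem}
\label{convexity}
Let $n \geq 2$. Consider an immersed ancient solution in $\mathbb{R}^{n+1}$ with $|A| \leq \Lambda H$ for some constant $\Lambda$. Suppose that one of the following holds:
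\begin{itemize}
\item[(a)] The flow is proper.
\item[(b)] The flow is complete and has bounded curvature on compact time intervals.
\item[(c)] The flow is complete and uniformly $(n-1)$-convex.
\end{itemize}
Then $\lambda_1 \geq 0$ everywhere.
\end{theorem}

The inequality $\lambda_1+\hdots+\lambda_{n-1} \geq 0$ implies $|A| \leq C(n) H$. Together with \cite{BLL} and the classification of asymptotically cylindrical flows by Bamler and Lai \cite{Bamler-Lai}, this extends Theorem \ref{main.thm} to all degrees of convexity up to $n-1$:

\begin{corollary}
\label{classification}
Let $n \geq 3$. Consider an immersed ancient solution with $\lambda_1+\hdots+\lambda_{n-1}>0$ which satisfies (a), (b), or (c). Then its time slices bound convex domains. Either the union of these domains is a slab, or else the flow is, up to a Euclidean factor, a shrinking sphere, an ancient oval, a bowl soliton, or one of the entire translators constructed in \cite{HIMW}. In case (c), the slab does not occur.
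\end{corollary}

Mean convexity alone would not suffice in these statements, as the nonconvex examples in \cite{Mramor-Payne} and \cite{Davila-delPino-Wei} show. Wang's translators \cite{Wang} show that uniformity is needed in Theorem \ref{main.thm}. We do not know whether completeness alone suffices in Theorem \ref{convexity}. The only complete flows not covered by our proof are nonproper ones which contain, in a bounded time interval, a sequence of points where $H \to \infty$ and $A/H$ tends to a matrix of rank one (see Proposition \ref{exhaustion}).

Convexity of pinched ancient solutions was previously known under additional assumptions. White \cite{White} and Haslhofer and Kleiner \cite{Haslhofer-Kleiner} treated limit flows and noncollapsed flows. In \cite{CHHW} and \cite{Bamler-Lai}, the blow-down is assumed to be a cylinder of multiplicity one. Langford \cite{Langford1} treated compact solutions with bounded rescaled volume. Lee, Naff, and Zhu \cite{Lee-Naff-Zhu} assumed finite entropy and polynomial curvature growth. The closest result is that of Cheng \cite{Cheng}, who proved case (a) of Theorem \ref{convexity} for flows with uniformly bounded area ratios. Without area bounds, Ruatta \cite{Ruatta} classified proper ancient solutions, in any codimension, under the strong pinching condition $|A|^2 \leq (\frac{4}{3n}-\varepsilon) |H|^2$, which makes a pointwise gradient estimate available. Finally, case (b) applies to every complete translator with $|A| \leq \Lambda H$. For two-convex translators, convexity was shown by Spruck and Sun \cite{Spruck-Sun} and Xie and Yu \cite{Xie-Yu}.

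The main step is a local form of the convexity estimate of Huisken and Sinestrari \cite{Huisken-Sinestrari}:

\begin{theorem}
\label{local.convexity}
Let $n \geq 2$, and let $F: M \times [-R^2,0] \to \mathbb{R}^{n+1}$ be a mean curvature flow. Suppose that the set $\{|F| \leq R\}$ is compact, and that $H>0$ and $|A| \leq \Lambda H$ on this set. Then, for each $\varepsilon>0$,
\[\lambda_1 \geq -\varepsilon H - C(n,\Lambda,\varepsilon) \, R^{-1}\]
at all points with $|F|<\frac{R}{2}$ and $t \geq -\frac{R^2}{4}$.
\end{theorem}

The local estimates of Langford \cite{Langford2} and Cheng \cite{Cheng} are proved by Stampacchia iteration, and their constants depend on integrals over the hypersurface. The argument of \cite{White} and \cite{Haslhofer-Kleiner} applies the strong maximum principle to a smooth limit, and therefore needs local curvature bounds. Neither kind of control is available here. Instead, we apply the maximum principle to a functional on closed curves in $M$. If the second fundamental form is not that of a cylinder, then it cannot be almost parallel along a loop which encloses a definite area in a suitable plane. This forces a definite improvement of the pinching.

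Maximum principles over curves or pairs of points appear in work of Hamilton \cite{Hamilton} and Andrews \cite{Andrews}, among others. We vary our curves along the gradients of the coordinate functions and sum the second variations. This device is due to Lawson and Simons \cite{Lawson-Simons}; see \cite{Elworthy-Rosenberg} for its stochastic form.

In Section \ref{curves}, we compute the variations of weighted length and projected area. In Section \ref{infinity}, we construct an exhaustion function, which is needed only for nonproper flows. In Section \ref{loops}, we carry out the maximum principle argument. In Section \ref{pinching}, we iterate it to prove Theorems \ref{local.convexity} and \ref{convexity}. Section \ref{uniqueness} contains the proofs of Theorem \ref{main.thm} and Corollary \ref{classification}.

\section{Variation formulas for curves}

\label{curves}

Our conventions are $\partial_t F = -H\nu$ and $A = d\nu$. Given an orthonormal basis $e_1,\hdots,e_{n+1}$ of $\mathbb{R}^{n+1}$, we put $x_a = \langle F,e_a \rangle$ and $\nu_a = \langle \nu,e_a \rangle$. We abbreviate
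\[\Box = \partial_t - \Delta, \qquad \mathcal{J} = \Box - |A|^2.\]
The standard evolution equations \cite{Huisken} read $\Box x_a = 0$, $\mathcal{J} \nu_a = 0$, $\mathcal{J} H = 0$, and $\mathcal{J} A = 0$, where $A$ is viewed as an endomorphism of $TM$.

To compare curvatures at different points, we extend $A$ by zero on the normal line. This gives a function $\hat{A}$ with values in the symmetric $(n+1) \times (n+1)$ matrices. For a tangent vector $T$, we have
\begin{equation}
\label{derivative.of.A}
d\hat{A}(T) = \nabla_T A - \nu \otimes A^2 T - A^2 T \otimes \nu,
\end{equation}
where $\nabla_T A$ is extended in the same way. Differentiating again and using $\mathcal{J} A = 0$ and $\partial_t \nu = \nabla H$, we find
\begin{equation}
\label{heat.operator.of.A}
|\Box \hat{A}| \leq C(n) \, (|A| \, |\nabla A| + |A|^3).
\end{equation}

Consider the vector fields $X_a = \nabla x_a = e_a - \nu_a \nu$. They satisfy
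\begin{equation}
\label{X.identities}
\nabla_v X_a = -\nu_a \, Av, \qquad \sum_{a=1}^{n+1} \nu_a X_a = 0, \qquad \sum_{a=1}^{n+1} X_a X_a f = \Delta f
\end{equation}
for each tangent vector $v$ and each function $f$.

Let $S(\gamma,t)$ be a function of a Lipschitz curve $\gamma$ in $M$ and of time. If $X$ is a vector field on $M$ with local flow $\Phi_s$, we denote by $D_X S$ and $D_X^2 S$ the first and second derivatives of $s \mapsto S(\Phi_s \circ \gamma,t)$ at $s=0$. We set
\[\mathcal{D} S = \partial_t S - \sum_{a=1}^{n+1} D_{X_a}^2 S.\]
For $S(\gamma,t) = f(\gamma(0),t)$, this gives $\mathcal{D} S = \Box f$. We write $ds$ for arclength with respect to $g(t)$, $T$ for the unit tangent vector, and
\[\ell = \int_\gamma ds, \qquad \omega = \int_\gamma |A| \, ds, \qquad \ell_\varphi = \int_\gamma \varphi \, ds.\]
The oscillation of $\nu$ along $\gamma$ is at most $\omega$.

We need one more vector field. Given $\gamma$ and $t$, let $p=\gamma(0)$ and
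\[z = \langle F-F(p,t),\nu \rangle, \qquad Z = F-F(p,t)-z\nu.\]
Then $Z(p)=0$ and $\nabla_v Z = v - z \, Av$. Along $\gamma$, we have $|Z| \leq \ell$ and $|z| \leq \ell$. We also have $|z| \leq \omega \ell$, because $z(q)$ is the integral of $\langle T,\nu(q)-\nu \rangle$ over the part of $\gamma$ from $p$ to $q$.

\begin{lemma}
\label{length}
If $\varphi$ is a smooth nonnegative function, then
\[\mathcal{D} \ell_\varphi \geq \int_\gamma \mathcal{J} \varphi \, ds, \qquad |D_Z \ell_\varphi - \ell_\varphi| \leq \ell \int_\gamma (|\nabla \varphi| + |A| \varphi) \, ds.\]
\end{lemma}

\textbf{Proof.}
We differentiate the integrand $\varphi \, |v|$, where $v = \gamma' \neq 0$ is transported by the flow of the vector field. By (\ref{X.identities}), we have $D_{X_a} |v|^2 = -2\nu_a A(v,v)$ and
\[D_{X_a}^2 |v|^2 = -2A(X_a,X_a) A(v,v) - 2\nu_a (\nabla_{X_a} A)(v,v) + 4\nu_a^2 \, |Av|^2.\]
The sum over $a$ equals $-2H A(v,v) + 4|Av|^2$. It follows that $D_{X_a} |v| = -\nu_a A(T,T) \, |v|$ and
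\[\sum_a D_{X_a}^2 |v| = \big ( -H A(T,T) + 2|AT|^2 - A(T,T)^2 \big ) \, |v|.\]
The mixed term $\sum_a (X_a \varphi) \, D_{X_a} |v|$ vanishes, since $\sum_a \nu_a X_a = 0$. Using $\partial_t |v| = -H A(T,T) \, |v|$, we obtain
\[\mathcal{D} \ell_\varphi = \int_\gamma \Big ( \Box \varphi - \big ( 2|AT|^2 - A(T,T)^2 \big ) \, \varphi \Big ) \, ds.\]
In an orthonormal frame whose first vector is $T$, we have $2|AT|^2 - A(T,T)^2 = A_{11}^2 + 2\sum_{j>1} A_{1j}^2 \leq |A|^2$. This gives the first inequality. The second follows from $D_Z \ell_\varphi = \int_\gamma (Z\varphi + \varphi - z A(T,T) \varphi) \, ds$. \qed \\

By a \textit{loop} we mean a Lipschitz curve $\gamma: [0,1] \to M$ with $\gamma(0)=\gamma(1)$. The signed area enclosed by its projection to the $(x_1,x_2)$-plane is
\[\alpha(\gamma,t) = \int_\gamma x_1 \, dx_2.\]

\begin{lemma}
\label{area}
For every loop, we have
\[|D_{X_a} \alpha| \leq 4\omega\ell, \qquad |D_Z \alpha - 2\alpha| \leq \omega\ell^2, \qquad |\mathcal{D} \alpha| \leq 2\omega^2.\]
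\end{lemma}

\textbf{Proof.}
Integration by parts gives $D_X \alpha = \int_\gamma (Xx_1) \, dx_2 - (Xx_2) \, dx_1$ for each vector field $X$. The functions $X_a x_i = \delta_{ai} - \nu_a \nu_i$ have oscillation at most $2\omega$ along $\gamma$. Since $\gamma$ is closed, the first estimate follows. Next, $Zx_i = x_i - x_i(p) - z\nu_i$, so that
\[D_Z \alpha = 2\alpha - \int_\gamma z \, (\nu_1 \, dx_2 - \nu_2 \, dx_1).\]
This implies the second estimate. Finally, since $\Box x_i = 0$, only the mixed terms contribute to $\mathcal{D} \alpha$:
\[\mathcal{D} \alpha = -2\sum_a \int_\gamma (X_a x_1) \, d(X_a x_2) = 2\int_\gamma \nu_2 \, d\nu_1 = 2\int_\gamma (\nu_2-\nu_2(p)) \, d\nu_1.\]
This implies the third estimate. \qed \\

The next lemma is an integrated form of the commutation formula for $\nabla^2 A$ (Simons' identity). It uses information only on the loop itself, and not on a spanning surface.

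\begin{lemma}
\label{holonomy}
Let $A_0$ be a symmetric $(n+1) \times (n+1)$ matrix with $|A_0| \leq \Lambda$, $A_0 e_1 = \lambda e_1$, and $A_0 e_2 = \mu e_2$. Let $\eta \in (0,1)$, and let $\gamma$ be a loop based at $p$. If $|\nu(p)-e_{n+1}| \leq \eta$ and $|\hat{A}-A_0| \leq 2\eta$ along $\gamma$, then
\[\int_\gamma |\nabla A| \, ds \geq |\lambda\mu(\lambda-\mu)| \, |\alpha| - C_0 \, \eta \, \ell^2,\]
where $C_0>0$ depends only on $\Lambda$.
\end{lemma}

\textbf{Proof.}
For $i=1,2$, consider the constant vector $v_i = e_i - \nu_i(p) \nu(p)$ and the function $y_i = \langle \nu,v_i \rangle$. Then $|v_i| \leq 1$, $|v_i-e_i| \leq \eta$, and $y_i(p)=0$. Integrating (\ref{derivative.of.A}) around $\gamma$ gives
\[\int_\gamma \langle (\nabla_T A) v_1,v_2 \rangle \, ds = \int_\gamma \big ( y_1 \langle A^2 T,v_2 \rangle + y_2 \langle A^2 T,v_1 \rangle \big ) \, ds.\]
Along $\gamma$, we have $\frac{dy_1}{ds} = \langle AT,v_1 \rangle = \lambda \frac{dx_1}{ds} + O(\eta)$. Hence $y_1 = \lambda (x_1-x_1(p)) + O(\eta\ell)$. Moreover, $\langle A^2 T,v_1 \rangle = \lambda^2 \frac{dx_1}{ds} + O(\eta)$. The same formulas hold for the index $2$, with $\mu$ in place of $\lambda$. Thus, the right hand side equals $(\lambda\mu^2 - \mu\lambda^2) \, \alpha + O(\eta\ell^2)$. \qed \\

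We will measure pinching by the endomorphism $B = A/H$. Let $f$ be a smooth $O(n)$-invariant function on symmetric matrices. The equations $\mathcal{J} A = 0$ and $\mathcal{J} H = 0$ give $\Box B = 2\nabla_{\nabla \log H} B$, and therefore
\begin{equation}
\label{evolution.of.f}
\mathcal{J} (H f(B)) = -H \sum_{i=1}^n f''(B)(\nabla_i B,\nabla_i B).
\end{equation}
The following consequence of the Codazzi equations goes back to Huisken \cite{Huisken}.

\begin{lemma}
\label{codazzi}
Suppose that, at some point, $|B| \leq \Lambda$ and at least two eigenvalues of $B$ have absolute value at least $\beta>0$. Then $|\nabla H| + |\nabla A| \leq C(n,\Lambda,\beta) \, H \, |\nabla B|$ at that point.
\end{lemma}

\textbf{Proof.}
We work in a basis which diagonalizes $B$. Given $k$, choose $i \neq k$ with $|B_{ii}| \geq \beta$. The identity $\nabla_k A_{ii} = \nabla_i A_{ik}$ gives $B_{ii} \nabla_k H = H (\nabla_i B_{ik} - \nabla_k B_{ii})$. This bounds $\nabla H$, and hence also $\nabla A = H \nabla B + \nabla H \otimes B$. \qed

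\section{An exhaustion function for complete solutions}

\label{infinity}

A continuous function $\rho$ satisfies $\Box \rho \geq -1$ \textit{in the barrier sense} if, near each point $(q,t)$, there is a smooth function $\tilde{\rho} \geq \rho$ such that $\tilde{\rho} = \rho$ and $\Box \tilde{\rho} \geq -1$ at $(q,t)$.

\begin{definition}
\label{tame}
Let $I$ be a compact interval, and let $\mathbb{B} \subset \mathbb{R}^{n+1}$ be a closed ball. A flow $F: M \times I \to \mathbb{R}^{n+1}$ is \textit{tame over $\mathbb{B}$} if one of the following holds:
\begin{itemize}
\item[(i)] The set $F^{-1}(\mathbb{B})$ is compact. In this case, we put $\rho=0$.
\item[(ii)] The flow is complete, and there is a continuous proper function $\rho: M \times I \to [0,\infty)$ with $\Box \rho \geq -1$ in the barrier sense.
\end{itemize}
\end{definition}

Tameness is preserved under parabolic rescaling, and under passing to a smaller ball or a smaller time interval. To construct $\rho$, we use the distance function of a conformal metric. The idea of taking a solution of the Jacobi equation as a conformal factor is due to Fischer-Colbrie \cite{Fischer-Colbrie}, and the resulting inequality is an analogue of Lemma 8.3 in \cite{Perelman}.

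\begin{proposition}
\label{exhaustion}
Let $I$ be a compact interval, and let $F: M \times I \to \mathbb{R}^{n+1}$ be a complete flow with $H>0$ and $|A| \leq \Lambda H$. Suppose there are constants $N,\beta>0$ such that, wherever $H \geq N$, at least two principal curvatures have absolute value at least $\beta H$. Then the flow satisfies condition (ii).
\end{proposition}

\textbf{Proof.}
In this proof, constants may depend on the flow.

\textit{Step 1:} We first find a function $w \geq 1$ with $\mathcal{J} w \geq -C$. Let $\chi$ be a smooth function such that $\chi=0$ on $(-\infty,\log N]$, $\chi'=1$ on $[2+\log N,\infty)$, $0 \leq \chi' \leq 1$, and $\chi'' \leq 1$. For $\sigma>0$, let
\[w = 1 + H \, \big ( \Lambda^2 - |B|^2 + \sigma \chi(\log H) \big ) \geq 1.\]
Using (\ref{evolution.of.f}), we compute
\[\mathcal{J} w = (\sigma \chi' H - 1) \, |A|^2 + 2H \, |\nabla B|^2 - \sigma (\chi'+\chi'') \, H \, |\nabla \log H|^2.\]
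The last term vanishes where $H \leq N$. By Lemma \ref{codazzi}, we can fix $\sigma$ so small that the last two terms have nonnegative sum. The first term can be negative only where $H \leq \max \{e^2 N,\sigma^{-1}\}$, and there $|A|$ is bounded. Thus, $\mathcal{J} w \geq -C$.

\textit{Step 2:} Fix a point $o \in M$, and let $d(q,t)$ be the infimum of $\ell_w(\gamma,t)$ over all curves from $o$ to $q$. Since $w \geq 1$ and the flow is complete, curves which start at $o$ and have bounded $\ell_w$ remain in a compact set, uniformly in $t \in I$. By the Arzel\`a--Ascoli theorem, the infimum is attained, and $d$ is lower semicontinuous with compact sublevel sets. Upper semicontinuity follows from the definition. Hence $d$ is continuous and proper.

Choose a smooth function $\zeta$ on $M$ such that $\zeta(o)=0$ and $\zeta=1$ outside a compact set $K$. Let $q \notin K$ and $t \in I$, and let $\gamma$ be a minimizing curve for $d(q,t)$. We choose the basis of $\mathbb{R}^{n+1}$ so that $e_{n+1} = \nu(q,t)$, and put $Y_a = \zeta X_a$. Then
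\[\partial_t \ell_w - \sum_{a=1}^{n+1} D_{Y_a}^2 \ell_w \geq -C\ell \geq -C \, d(q,t).\]
Indeed, the left hand side is an integral with respect to arclength. Outside $K$, the integrand is at least $\mathcal{J} w \geq -C$ by the proof of Lemma \ref{length}. On $K$, it is bounded by compactness, uniformly in $t$ and in the choice of basis. The field $Y_{n+1}$ vanishes at both endpoints of $\gamma$, so $D_{Y_{n+1}}^2 \ell_w \geq 0$. We may therefore omit the term $a=n+1$ in this inequality.

For small $s \in \mathbb{R}^n$, let $\Psi_s$ be the time-one map of $\sum_{a=1}^n s_a Y_a$. It fixes $o$, and $s \mapsto \Psi_s(q)$ parametrizes a neighborhood of $q$. The formula
\[\tilde{d}(\Psi_s(q),t') = \ell_w(\Psi_s \circ \gamma,t')\]
defines a smooth function near $(q,t)$ which touches $d$ from above at $(q,t)$. By (\ref{X.identities}), we have $\Delta \tilde{d} = \sum_{a=1}^n D_{Y_a}^2 \ell_w$ at that point. Consequently, $\Box \tilde{d} \geq -Cd$ at $(q,t)$. The triangle inequality for the metric $w^2 g(t)$ gives $|\nabla \tilde{d}| \leq w$ at $(q,t)$.

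\textit{Step 3:} Let $\vartheta$ be a smooth nondecreasing function which vanishes on the interval $[0,1+\max_{K \times I} d]$ and agrees with the logarithm for large arguments. Then $\vartheta(d)$ is proper, and it vanishes near $K \times I$. At any other point, $\vartheta(\tilde{d})$ is an upper barrier, and
\[\Box \vartheta(\tilde{d}) \geq -Cd \, \vartheta'(d) - \max \{\vartheta''(d),0\} \, w^2.\]
The first term on the right is bounded, and the second has compact support. We may thus take $\rho$ to be a small positive multiple of $\vartheta(d)$. \qed

\section{A maximum principle for loops}

\label{loops}

This section contains the main argument: a quantitative strong maximum principle at points where the curvature is not that of a cylinder. The size of the curvature is prescribed at a single point only.

\begin{proposition}
\label{key}
Given $n \geq 2$, $\Lambda \geq 1$, and $\kappa \in (0,1)$, there is a constant $\delta>0$ for which the following holds. Let $F: M \times [-1,0] \to \mathbb{R}^{n+1}$ be a flow which is tame over the closed unit ball, and which satisfies $H>0$ and $|A| \leq \Lambda H$ on $\mathcal{U} = \{|F|<1\}$. Suppose that $F(p_0,0)=0$, that $H(p_0,0)=1$, and that two principal curvatures $\lambda,\mu$ at $(p_0,0)$ satisfy
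\[|\lambda\mu(\lambda-\mu)| \geq \kappa.\]
Put $A_0 = \hat{A}(p_0,0)$ and $\mathcal{G} = \mathcal{U} \cap \{|\hat{A}-A_0| \leq \kappa\}$. If $u \geq 0$ is a smooth function on $\mathcal{U}$ with
\begin{equation}
\label{inequality.for.u}
\mathcal{J} u \geq -\delta \, |A|^2 + \kappa \, 1_{\mathcal{G}} \, |\nabla A|^2,
\end{equation}
then $u(p_0,0) > \delta$.
\end{proposition}

\textbf{Proof.}
Suppose that $u(p_0,0) \leq \delta$. We choose coordinates such that $\nu(p_0,0) = e_{n+1}$, $A_0 e_1 = \lambda e_1$, and $A_0 e_2 = \mu e_2$. Let
\[L=200, \qquad \eta = \min \Big \{ \frac{1}{8},\frac{\kappa}{2},\frac{\kappa}{2C_0 L^2} \Big \},\]
where $C_0$ is the constant in Lemma \ref{holonomy}. We will choose a small constant $\tau_1>0$ and then $\delta \in (0,1)$, both depending only on $n,\Lambda,\kappa$. The constants $C$ and $C_1$ below depend only on $n,\Lambda,\kappa$, and not on the choice of $\tau_1$ or $\delta$.

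\textit{Step 1:} We construct a weight $\varphi$ on the open set
\[\mathcal{V} = \mathcal{U} \cap \Big \{ |\nu-e_{n+1}| < \frac{1}{2} \Big \}.\]
As in the interior estimates of Ecker and Huisken \cite{Ecker-Huisken}, we gain a favorable term by subtracting a constant from a component of the normal. The function $\psi = 2\nu_{n+1}-1 = 1-|\nu-e_{n+1}|^2$ satisfies $\mathcal{J} \psi = |A|^2$. On $\mathcal{V}$, we have $\frac{3}{4} < \psi \leq 1$ and $|\nabla \log \psi| \leq 3|A|$. Define
\[U_1 = \psi + H, \qquad U_2 = \psi + \delta^{-1} u, \qquad W_i = \sqrt{\psi \, U_i},\]
and
\[\varphi = U_1 + W_1 + W_2.\]
Then $\varphi \geq \max \{1,H\}$ and $\varphi(p_0,0) \leq 2+2\sqrt{2} < 5$. Moreover, $\mathcal{J} U_1 \geq 0$, and (\ref{inequality.for.u}) gives $\mathcal{J} U_2 \geq \kappa \delta^{-1} \, 1_{\mathcal{G}} \, |\nabla A|^2$. By the chain rule,
\[\mathcal{J} W_i = W_i \, \Big ( \frac{|A|^2}{2\psi} + \frac{1}{4} \, |\nabla \log U_i - \nabla \log \psi|^2 \Big ) + \frac{\psi}{2W_i} \, \mathcal{J} U_i.\]
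Let $Q_i = |A| + |\nabla \log U_i|$. Since $Q_i \leq 4|A| + |\nabla \log U_i - \nabla \log \psi|$, the expression in parentheses is at least $\frac{1}{36} Q_i^2$. Therefore,
\[\mathcal{J} \varphi \geq \frac{1}{36} \sum_{i=1}^2 W_i Q_i^2 + \frac{\kappa}{4\delta} \, 1_{\mathcal{G}} \, \frac{|\nabla A|^2}{\varphi}.\]
On the other hand, $|\nabla W_i| + |A| \, W_i \leq 3W_i Q_i$. Using $U_1^{\frac{1}{2}} \leq 2W_1$ and $U_1 \leq 1+\sqrt{n} \, Q_1$, we also obtain
\[|\nabla U_1| + |A| \, U_1 = U_1 Q_1 \leq 2W_1 \, (1+\sqrt{n} \, Q_1)^{\frac{1}{2}} \, Q_1.\]
Hence $|\nabla \varphi| + |A| \varphi \leq C \sum_i W_i (1+Q_i)^{\frac{3}{2}}$. As the exponent is less than $2$, Young's inequality yields
\begin{equation}
\label{inequality.for.weight}
\mathcal{J} \varphi - L \, (|\nabla \varphi| + |A| \varphi) \geq -C\varphi + \frac{\kappa}{4\delta} \, 1_{\mathcal{G}} \, \frac{|\nabla A|^2}{\varphi}
\end{equation}
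on $\mathcal{V}$. This holds however large the curvature may be.

\textit{Step 2:} We next define a function which confines the base point of a loop. With $\rho$ as in Definition \ref{tame}, let
\[P = \eta^{-2} \, \big ( |F|^2 + |\nu-e_{n+1}|^2 + |\hat{A}-A_0|^2 \big ) + \delta^{-\frac{1}{2}} u + \sigma \rho.\]
We require $\delta^{\frac{1}{2}} \leq \frac{1}{40}$, and we choose $\sigma \in (0,1]$, depending on the flow, so that $\sigma \rho(p_0,0) \leq \frac{1}{40}$. Then $P \geq 0$ and $P(p_0,0) \leq \frac{1}{20}$.

A point where $P<1$ lies in $\mathcal{G}$, so $|A| \leq \Lambda+1$ there. Recall that $\Box |F|^2 = -2n$ and $\Box |\nu-e_{n+1}|^2 = -2|A|^2 \nu_{n+1}$. By (\ref{derivative.of.A}) and (\ref{heat.operator.of.A}), we have $\Box |\hat{A}-A_0|^2 \geq -C(1+|\nabla A|^2)$ at such a point. Finally, (\ref{inequality.for.u}) gives $\Box (\delta^{-\frac{1}{2}} u) \geq -C + \kappa \delta^{-\frac{1}{2}} |\nabla A|^2$ there. If $\delta$ is small enough, we conclude that
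\begin{equation}
\label{inequality.for.P}
\Box P \geq -C \quad \text{on } \{P<1\}
\end{equation}
in the barrier sense.

\textit{Step 3:} Let $\tau_0 \in (0,\tau_1]$. For $t \in [-\tau_1,0]$, we put $\tau = \tau_0-t$, so that $|t| < \tau \leq 2\tau_1$. A loop is \textit{admissible} at time $t$ if it lies in the time-$t$ slice of $\mathcal{V}$. For such a loop, we define
\[S(\gamma,t) = \frac{\ell_\varphi(\gamma,t)}{L\tau} + 4 \, \Big ( \frac{\alpha(\gamma,t)}{\pi\tau^2} - 1 \Big )^2 + P(\gamma(0),t).\]
All three terms are nonnegative. Let $m(t) \in [0,\infty]$ be the infimum of $S(\cdot,t)$ over all admissible loops.

Near $p_0$, the hypersurface at time $0$ is a graph over its tangent plane. Lift the positively oriented circle of radius $\tau_0$ about the origin in the $(x_1,x_2)$-plane to this graph. The resulting loop has $\alpha = \pi\tau_0^2$. As $\tau_0 \to 0$, its value of $S$ tends to
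\[\frac{2\pi \varphi(p_0,0)}{L} + P(p_0,0) \leq \frac{\pi+1}{20} < \frac{1}{4}.\]
We can therefore fix $\tau_0$, depending on the flow, so that $m(0) \leq \frac{1}{4}$.

Now consider any admissible loop with $S(\gamma,t) \leq \frac{1}{2}$. Since $\varphi \geq 1$ and $|A| \leq \Lambda \varphi$, we have
\begin{equation}
\label{bounds.for.loop}
\ell \leq \ell_\varphi \leq L\tau, \qquad \omega \leq \Lambda L\tau, \qquad \Big | \frac{\alpha}{\pi\tau^2} - 1 \Big | \leq \frac{1}{2}.
\end{equation}
At the base point, $|F|$, $|\nu-e_{n+1}|$, and $|\hat{A}-A_0|$ are all less than $\eta$. We require $2\Lambda L\tau_1 \leq \frac{1}{8}$. Then $|F| \leq \frac{1}{4}$ and $|\nu-e_{n+1}| \leq \frac{1}{4}$ along the entire loop.

All these loops, for all $t \in [-\tau_1,0]$, lie in one compact subset of $M$. In case (i) of Definition \ref{tame}, this is immediate. In case (ii), the base points lie in the compact set $\{\sigma\rho \leq 1\}$ and the lengths are bounded, so it follows from completeness. Hence any sequence $(\gamma_j,t_j)$ with $S(\gamma_j,t_j) \leq \frac{1}{2}$ has, after parametrization with constant speed, a subsequence which converges uniformly with bounded Lipschitz constants. The limit is admissible. Under this convergence, $\ell_\varphi$ is lower semicontinuous, while $\alpha$ and $P$ are continuous. Consequently, $\min \{m,\frac{1}{2}\}$ is lower semicontinuous, and $m(t)$ is attained whenever $m(t) < \frac{1}{2}$.

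\textit{Step 4:} We claim that, if $\tau_1$ is small enough, every admissible loop with $S(\gamma,t) \leq \frac{1}{2}$ satisfies
\begin{equation}
\label{lower.bound.for.gradient}
\int_\gamma 1_{\mathcal{G}} \, |\nabla A| \, ds \geq \kappa\tau^2.
\end{equation}
Suppose first that $|\hat{A}-A_0| \leq 2\eta$ along $\gamma$. Then $\gamma$ lies in $\mathcal{G}$. By Lemma \ref{holonomy} and (\ref{bounds.for.loop}), the integral is at least $\frac{\pi}{2} \kappa\tau^2 - C_0 \eta L^2 \tau^2 \geq \kappa\tau^2$.

Otherwise, follow $\gamma$ from its base point until $|\hat{A}-A_0|$ first reaches $2\eta$. This arc lies in $\mathcal{G}$, and $\hat{A}$ changes by at least $\eta$ along it. By (\ref{derivative.of.A}),
\[\eta \leq \int_\gamma 1_{\mathcal{G}} \, |\nabla A| \, ds + 2(\Lambda+1)^2 L\tau.\]
For small $\tau_1$, the integral is then at least $\frac{\eta}{2} \geq \kappa\tau^2$. This proves (\ref{lower.bound.for.gradient}). By the Cauchy--Schwarz inequality, it follows that
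\begin{equation}
\label{dissipation}
\int_\gamma 1_{\mathcal{G}} \, \frac{|\nabla A|^2}{\varphi} \, ds \geq \frac{\kappa^2 \tau^4}{\ell_\varphi} \geq \frac{\kappa^2 \tau^3}{L}.
\end{equation}

\textit{Step 5:} Suppose that $m(t) < \frac{1}{2}$, and let $\gamma$ be a minimizer, with base point $p$. We replace $\rho$ by a smooth upper barrier at $(p,t)$, and call the resulting functions $\tilde{P}$ and $\tilde{S}$. Then $\tilde{S} \geq S$ near $(\gamma,t)$, with equality at $(\gamma,t)$. Admissibility is an open condition, so minimality gives $D_Z \tilde{S} = 0$ and $D_{X_a}^2 \tilde{S} \geq 0$. Thus,
\[\partial_t \tilde{S} \geq \mathcal{D}' \tilde{S} \quad \text{at } (\gamma,t), \qquad \text{where } \mathcal{D}' = \mathcal{D} - \tau^{-1} D_Z.\]
The term $\tau^{-1} D_Z$ compensates for the dependence of $\tau$ on $t$. We estimate the three terms of $\tilde{S}$ in turn.

For the first term, we use Lemma \ref{length} and $\ell \leq L\tau$, followed by (\ref{inequality.for.weight}), (\ref{bounds.for.loop}), and (\ref{dissipation}):
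\begin{align*}
\mathcal{D}' \Big ( \frac{\ell_\varphi}{L\tau} \Big )
&= \frac{1}{L\tau} \, \Big ( \mathcal{D} \ell_\varphi + \frac{\ell_\varphi - D_Z \ell_\varphi}{\tau} \Big ) \\
&\geq \frac{1}{L\tau} \int_\gamma \big ( \mathcal{J} \varphi - L \, (|\nabla \varphi| + |A| \varphi) \big ) \, ds \\
&\geq -C + \frac{\kappa^3 \tau^2}{4L^2 \delta}.
\end{align*}
For the second term, let $y = \frac{\alpha}{\pi\tau^2}$. Lemma \ref{area} and (\ref{bounds.for.loop}) give $|D_{X_a} y| \leq C$ and
\[|\mathcal{D}' y| = \frac{1}{\pi\tau^2} \, \Big | \mathcal{D} \alpha + \frac{2\alpha - D_Z \alpha}{\tau} \Big | \leq \frac{2\omega^2 + \tau^{-1} \omega\ell^2}{\pi\tau^2} \leq C.\]
Hence
\[\mathcal{D}' (y-1)^2 = 2(y-1) \, \mathcal{D}' y - 2\sum_a (D_{X_a} y)^2 \geq -C.\]
For the third term, we note that $Z(p)=0$. Its contribution is therefore $\Box \tilde{P}(p,t)$, which is at least $-C$ by (\ref{inequality.for.P}). Adding these estimates and using $\tau \geq |t|$, we arrive at
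\begin{equation}
\label{growth}
\partial_t \tilde{S}(\gamma,t) > -C_1 + \frac{\kappa^3 t^2}{4L^2 \delta},
\end{equation}
where $C_1>0$ depends only on $n,\Lambda,\kappa$.

\textit{Step 6:} We fix $\tau_1$ so that the requirements above hold and $C_1 \tau_1 \leq \frac{1}{8}$. Let
\[h(t) = \frac{1}{4} - C_1 t + \frac{\kappa^3 t^3}{12L^2 \delta}.\]
Then $h \leq \frac{3}{8}$ on $[-\tau_1,0]$, and $h'$ is the right hand side of (\ref{growth}). We fix $\delta$ so small that the requirements of Step 2 hold and $h(-\tau_1)<0$.

The set of times $t \in [-\tau_1,0]$ with $m(t) \leq h(t)$ is closed and contains $0$, by Step 3. Let $t_*$ be its smallest element. Since $m \geq 0$, we have $t_* > -\tau_1$. Take a minimizer $\gamma$ at time $t_*$. By (\ref{growth}), for $t$ slightly less than $t_*$,
\[m(t) \leq S(\gamma,t) \leq \tilde{S}(\gamma,t) < h(t).\]
This contradicts the choice of $t_*$, and Proposition \ref{key} is proved. \qed

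\section{Proof of convexity}

\label{pinching}

We call a symmetric $n \times n$ matrix \textit{cylindrical} if it equals $\frac{1}{k}$ times an orthogonal projection of rank $k$, for some $k \in \{1,\hdots,n\}$. A symmetric matrix of trace $1$ is cylindrical if and only if $\lambda\mu(\lambda-\mu)=0$ for any two of its eigenvalues $\lambda,\mu$.

Let $\mathcal{K}$ be a compact, $O(n)$-invariant set of symmetric matrices of trace $1$ which contains $\frac{1}{n} \, \text{\rm id}$. Let $\mathcal{C}$ be the convex hull of the cylindrical matrices in $\mathcal{K}$. That the flow pinches toward $\mathcal{C}$ is the pinching principle formulated by Langford \cite{Langford1} for compact flows. We prove a local version with universal constants.

\begin{theorem}
\label{local.pinching}
Let $F: M \times [-R^2,0] \to \mathbb{R}^{n+1}$ be a flow which is tame over the closed ball of radius $R$ about the origin. For $r \leq R$, let $\mathcal{P}_r = \{|F|<r, \, t \geq -r^2\}$. If $H>0$ and $B \in \mathcal{K}$ on $\mathcal{P}_R$, then, for each $\varepsilon>0$,
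\[\text{\rm dist}(B,\mathcal{C}) \leq \varepsilon + \frac{C(\mathcal{K},\varepsilon)}{RH} \quad \text{on } \mathcal{P}_{R/2}.\]
\end{theorem}

\textbf{Proof.}
\textit{Step 1:} The function $\text{\rm dist}(\cdot,\mathcal{C})$ is convex and $O(n)$-invariant. We convolve it with a radial mollifier and add a small multiple of the squared norm. This produces a smooth invariant function $f$ with $f'' \geq c>0$ and $|f - \text{\rm dist}(\cdot,\mathcal{C})| \leq \varepsilon$ on $\mathcal{K}$. Let $a_0 = \max \{2\varepsilon,\max_{\mathcal{K}} f\}$, and choose $\Lambda \geq 1$ so that $|B| \leq \Lambda$ on $\mathcal{K}$.

The compact set $\mathcal{K} \cap \{f \geq 2\varepsilon\}$ contains no cylindrical matrix. Hence there is a constant $\kappa_0>0$ such that each of its elements has eigenvalues $\lambda,\mu$ with $|\lambda\mu(\lambda-\mu)| \geq \kappa_0$. In particular, $|\lambda|,|\mu| \geq \frac{\kappa_0}{2\Lambda^2}$.

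Suppose that $A_0$ is the value of $\hat{A}$ at a point where $H=1$ and $f(B) \geq 2\varepsilon$. At any point where $\hat{A}$ is sufficiently close to $A_0$, we have $\frac{1}{2} \leq H \leq 2$, and two eigenvalues of $B$ have absolute value at least $\frac{\kappa_0}{8\Lambda^2}$. By Lemma \ref{codazzi}, we can find a positive constant $\kappa < \min \{1,\kappa_0\}$, depending only on $\mathcal{K}$ and $\varepsilon$, such that
\begin{equation}
\label{choice.of.kappa}
cH \, |\nabla B|^2 \geq \kappa \, |\nabla A|^2 \quad \text{wherever } |\hat{A}-A_0| \leq \kappa.
\end{equation}
Let $\delta = \delta(n,\Lambda,\kappa)$ be given by Proposition \ref{key}.

\textit{Step 2:} Let $0<r'<r \leq R$. Suppose that $Hf(B) \leq aH+b$ on $\mathcal{P}_r$, where $a,b \geq 0$ are constants. We claim that
\begin{equation}
\label{improvement}
Hf(B) \leq \max \{a-\delta,2\varepsilon\} \, H + b + a_0 \max \Big \{ \frac{b}{\delta},\frac{2}{r-r'} \Big \} \quad \text{on } \mathcal{P}_{r'}.
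\end{equation}
It is enough to consider a point $(p_0,t_0) \in \mathcal{P}_{r'}$ where $f(B) \geq 2\varepsilon$ and
\[H_0 := H(p_0,t_0) \geq \max \Big \{ \frac{b}{\delta},\frac{2}{r-r'} \Big \},\]
since (\ref{improvement}) is obvious at all other points. The set where $|F-F(p_0,t_0)| \leq H_0^{-1}$ and $t_0-H_0^{-2} \leq t \leq t_0$ is contained in $\mathcal{P}_r$. We translate $(F(p_0,t_0),t_0)$ to the origin and rescale by the factor $H_0$. On the rescaled flow, the function
\[u = aH + \frac{b}{H_0} - Hf(B)\]
is nonnegative for $|F|<1$ and $-1 \leq t \leq 0$. By (\ref{evolution.of.f}),
\[\mathcal{J} u \geq -\frac{b}{H_0} \, |A|^2 + cH \, |\nabla B|^2.\]
In view of (\ref{choice.of.kappa}) and $b \leq \delta H_0$, all the hypotheses of Proposition \ref{key} are satisfied. Therefore, $a + \frac{b}{H_0} - f(B) > \delta$ at $(p_0,t_0)$. This proves (\ref{improvement}).

\textit{Step 3:} We start with $a=a_0$, $b=0$, and $r=R$. We apply Step 2 a total of $k = \lceil a_0/\delta \rceil$ times, reducing the radius by $\frac{R}{2k}$ each time. The outcome is $Hf(B) \leq 2\varepsilon H + C(\mathcal{K},\varepsilon) R^{-1}$ on $\mathcal{P}_{R/2}$. This is the assertion with $3\varepsilon$ in place of $\varepsilon$. \qed \\

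\textbf{Proof of Theorem \ref{local.convexity}.}
We may assume $\Lambda \geq 1$. Take $\mathcal{K} = \{B: \text{\rm tr} \, B = 1, \, |B| \leq \Lambda\}$. All elements of $\mathcal{C}$ are positive semidefinite, so $\lambda_1 \geq -H \, \text{\rm dist}(B,\mathcal{C})$. The result now follows from Theorem \ref{local.pinching}. \qed \\

\textbf{Proof of Theorem \ref{convexity}.}
On each compact time interval, the flow is tame over every ball. In case (a), this holds by definition. In case (b), we apply Proposition \ref{exhaustion} with $N$ larger than the supremum of $H$ on that interval. In case (c), Proposition \ref{exhaustion} applies because $\lambda_n \geq \lambda_{n-1} \geq \frac{\beta}{n-1} H$.

Given any point of the flow, we translate it to the origin in space-time and apply Theorem \ref{local.pinching}, with $\mathcal{K}$ as in the preceding proof. At that point, we obtain $\lambda_1 \geq -\varepsilon H - C(n,\Lambda,\varepsilon) R^{-1}$ for all $R>0$ and $\varepsilon>0$. We let $R \to \infty$ and then $\varepsilon \to 0$. \qed

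\section{Classification of ancient solutions}

\label{uniqueness}

We use the following known results. A \textit{convex ancient solution} is one whose time slices are boundaries of convex domains $\Omega_t$.

\begin{itemize}
\item[(A)] (Sacksteder \cite{Sacksteder}.) A smooth, complete, connected, immersed hypersurface in $\mathbb{R}^{n+1}$ whose sectional curvature is nonnegative and not identically zero is embedded and bounds a convex domain.
\item[(B)] (Bourni, Langford, and Lynch \cite{BLL}, Theorems 1.1--1.3.) For a convex ancient solution with $H>0$, either $\bigcup_t \Omega_t$ is a slab, or else the inscribed radius is at least $H^{-1}$ at every point. The first case is impossible if the flow is uniformly $(n-1)$-convex.
\item[(C)] (\cite{BLL}, Corollary 1.7, which builds on \cite{Brendle-Choi} and \cite{ADS}.) For $n \geq 3$, every uniformly two-convex, convex ancient solution is one of the four solutions listed in Theorem \ref{main.thm}.
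\item[(D)] (Bamler and Lai \cite{Bamler-Lai}, Theorem 1.2.) Suppose that the parabolic blow-down of an ancient solution is a shrinking $S^{n-k} \times \mathbb{R}^k$ of multiplicity one, where $0 \leq k<n$. Then, up to a Euclidean factor, the solution is a shrinking sphere, an ancient oval, a bowl soliton, or one of the entire translators of \cite{HIMW}.
\end{itemize}

\begin{lemma}
\label{bounds.convex.domain}
An ancient solution which satisfies the assumptions of Corollary \ref{classification} is a proper, embedded, convex ancient solution.
\end{lemma}

\textbf{Proof.}
The inequality $\lambda_1+\hdots+\lambda_{n-1}>0$ gives $0 < \lambda_{n-1} \leq \lambda_n \leq H$ and $\lambda_1 \geq -(n-2)H$. Thus $|A| \leq C(n) H$, and Theorem \ref{convexity} gives $\lambda_1 \geq 0$. Since $\lambda_{n-1} \lambda_n>0$, it follows from (A) that $F(\cdot,t)$ is an embedding onto the boundary of a convex domain $\Omega_t$.

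To check properness, suppose that $t_j \to t$ and that $F(q_j,t_j)$ converges. For each fixed point of $M$, the position and the supporting halfspace at time $t_j$ converge to those at time $t$. Hence $\Omega_{t_j} \to \Omega_t$ locally in the Hausdorff sense, and $F(q_j,t_j) \to F(q,t)$ for some $q \in M$. Fix $y \in \Omega_t$. For large $j$, radial projection from $y$ is injective on $\partial \Omega_{t_j}$. By the inverse function theorem, the projected image of a compact neighborhood of $q$ covers a fixed neighborhood of the direction of $F(q,t)-y$, for all large $j$. So $q_j$ eventually lies in that compact neighborhood. \qed \\

\textbf{Proof of Theorem \ref{main.thm}.}
Since $\lambda_1+\lambda_2 \geq \beta H$ implies $\lambda_2>0$, and since $n \geq 3$, the flow is uniformly $(n-1)$-convex. By Lemma \ref{bounds.convex.domain}, it is a convex ancient solution. The assertion follows from (C). \qed \\

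\textbf{Proof of Corollary \ref{classification}.}
By Lemma \ref{bounds.convex.domain} and (B), the flow is convex, and it is noncollapsed unless $\bigcup_t \Omega_t$ is a slab. The slab is excluded in case (c). The blow-down of a noncollapsed ancient solution with $H>0$ is a shrinking sphere or cylinder of multiplicity one (\cite{Haslhofer-Kleiner}, Theorem 1.11). It does not depend on the sequence of scales (see \cite{Colding-Minicozzi} and the discussion following Definition 1.1 in \cite{Bamler-Lai}). Hence (D) applies. \qed

\end{document}
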